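\documentclass[a4paper,10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathcal]{euscript}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newlist{thmlist}{enumerate}{1}
\setlist[thmlist,1]{label={\em(\roman*)},ref={(\roman*)},leftmargin=*,align=left}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}
\newtheorem{notat}[subsubsection]{Notation}

\newcommand{\SH}{\mathbf{SH}}
\newcommand{\RigH}{\mathbf{RigH}}
\newcommand{\RigSH}{\mathbf{RigSH}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
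\newcommand{\sW}{\mathcal{W}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Integral tilting in motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F42; Secondary 14G22, 14G45}

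\begin{document}

\begin{abstract}
We show that the Nisnevich $\B^1$-homotopy category of smooth rigid analytic spaces over a perfectoid field $K$ depends only on the ring $K^\circ/\varpi$, for any pseudo-uniformizer $\varpi$.
It is therefore unchanged by tilting.
The equivalence is unstable and integral, whereas earlier tilting theorems for rigid analytic motives needed \'etale descent and the inversion of the residue characteristic.
\end{abstract}

\maketitle
\tableofcontents
\parskip 0.2cm

\section{Introduction}

Let $K$ be a perfectoid field of residue characteristic $p$, with tilt $K^\flat$.
The theorem of Fontaine and Wintenberger \cite{FW}, in the form given by Scholze \cite[Theorem~3.7]{Sch12}, identifies the small \'etale sites of $K$ and $K^\flat$.
One can think of it in two ways.
In the spirit of Deligne's theorem on close local fields \cite{Del}, the valuation rings of $K$ and $K^\flat$ are two \emph{deformations} of one ring $K^\circ/\varpi$.
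Alternatively, tilting is the mixed characteristic counterpart of \emph{perfection}.

Motivic homotopy theory tells these two points of view apart.
It ignores nilpotent thickenings integrally, by the localization theorem of Morel and Voevodsky \cite{MV}.
For perfection, Elmanto and Khan \cite{EK} proved that $\SH$ is invariant once $p$ is inverted, and that it is not invariant otherwise.
Indeed $p$ is automatically invertible in the stable homotopy category built from perfect schemes \cite{DHW}.
The known tilting theorems for Ayoub's rigid analytic motives \cite{Ayo,AGV} pass through perfectoid covers and inherit this restriction.
Vezzani \cite{Vez} proved the first one, for \'etale motives with rational coefficients.
It was extended to \'etale motives with $\Z[1/p]$-coefficients by Bambozzi and Vezzani \cite{BV}, and rationally to perfectoid bases by Le~Bras and Vezzani \cite{LBV}.
In Scholze's Berkovich motives \cite{Sch24} tilting is built in, since every space is locally perfectoid for the arc-topology used there.

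We show that the first point of view removes all of these conditions.
The unstable Nisnevich homotopy category $\RigH(K)$ of smooth rigid analytic spaces depends only on $K^\circ/\varpi$ (Theorem~\ref{thm:main}).
Hence
\[
  \RigH(K)\simeq\RigH(K^\flat),\qquad \RigSH(K)\simeq\RigSH(K^\flat),
\]
with no prime inverted (Corollaries~\ref{cor:tilt} and~\ref{cor:stable}).
Thus tilting, unlike perfection, loses nothing at $p$.
To our knowledge no Nisnevich version was available even after inverting $p$.
As applications we obtain an integral Frobenius on homotopy types in characteristic zero, and we reduce two finiteness questions at $p$ from mixed to equal characteristic (\S\ref{sec:applications}).

The localization theorem does not apply directly, since a smooth rigid space need not have a smooth formal model.
We use instead the limit of all its models, whose local rings are essentially valuation rings.
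By Gabber--Ramero \cite{GR} and Bouis \cite{Bou}, these have a flat cotangent complex over $K^\circ$ modulo $\varpi$.
From this we deduce that homotopy types are determined by the tubes of finitely presented $K^\circ/\varpi$-algebras, affinoids of the kind used by Abbes and Saito \cite{AS}.
The main step (Proposition~\ref{prop:blowup}) says that $\A^1$-invariant sheaves on $K^\circ/\varpi$-algebras do not detect the passage from a smooth model to the limit of its admissible blow-ups, although these blow-ups are not defined modulo $\varpi$.
Its proof lowers the depth of a blow-up by dilatations, as in N\'eron's smoothening process \cite[Chapter~3]{BLR}.
We use neither perfectoid spaces, nor alterations, nor resolution of singularities.

\subsection{Conventions}

\subsubsection{}
We write $R=K^\circ$ and denote its residue field by $k$.
We fix a pseudo-uniformizer $\varpi$ and put $\Lambda=R/\varpi$.
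We assume that $\varpi$ divides $p$, which is harmless since we may always replace $\Lambda$ by its quotient by $p$.
As the value group is dense, we may write $\varpi=ab$ with $a$ and $b$ non-units of $R$.
For an $R$-algebra $A$ we put $\ov A=A/\varpi$.
Recall that $A$ is flat if and only if it is $\varpi$-torsion-free.
An ideal is \emph{admissible} if it is finitely generated and contains a power of $\varpi$.

\subsubsection{}
We denote by $\RigH(K)$ the $\infty$-category of $\B^1$-invariant sheaves of spaces on smooth rigid analytic $K$-spaces, for the Nisnevich topology of \cite[Definition~1.4.4]{AGV}.
Its stabilization is $\RigSH^\eff(K)$, and inverting the pointed unit circle $\{|t|=1\}$ gives $\RigSH(K)$.
The ball $\B^1$ represents the sheaf $\sO^+$.

Let $\sF$ be the category of quasi-compact flat formal $R$-schemes, topologically of finite type, each of whose connected components has smooth equidimensional generic fibre.
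The special fibre of such a component is equidimensional of the same dimension.
By Raynaud's theorem \cite{BL1}, $\RigH(K)$ consists of the presheaves on $\sF$ that satisfy Nisnevich descent, invert admissible blow-ups, and are $\widehat\A^1$-invariant.
Unless qualified, \emph{sheaf} refers to the first two conditions.

\subsubsection{}
A map of spaces is \emph{$m$-connected} if its fibres are $(m-1)$-connected; this is no condition for $m<0$.
A presheaf is \emph{truncated} if there is an $n$ such that all its values are $n$-truncated.
A functor on rings is \emph{finitary} if it preserves filtered colimits.
We write $\sP(\Lambda)$ for the $\infty$-category of functors from finitely presented $\Lambda$-algebras to spaces, and extend such functors to finitary functors on all $\Lambda$-algebras.

\section{Deformation invariance}

\subsection{Main result and corollaries}

For a finitely presented $\Lambda$-algebra $B$, consider the sheaf $T(B)=\Hom_\Lambda(B,\sO^+/\varpi)$.
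If $B=R[t_1,\dots,t_m]/(\varpi,f_1,\dots,f_r)$, then the affinoid domain
\[
  \{|f_1|\le|\varpi|,\dots,|f_r|\le|\varpi|\}\subset\B^m
\]
is a torsor over $T(B)$ under $(\varpi\sO^+)^m$.
So the two define the same object of $\RigH(K)$ (Lemma~\ref{lem:torsor}), which we call the \emph{tube} of $B$.
Evaluation on tubes gives a functor
\[
  \Theta_K:\RigH(K)\to\sP(\Lambda),\qquad \Theta_K(G)(B)=\Maps(T(B),G).
\]

\begin{thm}\label{thm:main}
The functor $\Theta_K$ is fully faithful.
Let $K'$ be a second perfectoid field, with a pseudo-uniformizer $\varpi'$ and a ring isomorphism $K'^\circ/\varpi'\simeq\Lambda$.
Then $\Theta_K$ and $\Theta_{K'}$ have the same essential image.
In particular there is a canonical equivalence
\[
  \RigH(K)\simeq\RigH(K'),
\]
which for every $B$ takes the tube of $B$ over $K$ to the tube of $B$ over $K'$.
\end{thm}

\begin{rem}
The proof identifies the essential image: it is the closure under limits of the truncated $\A^1$-invariant sheaves for the topology $\tau$ of \ref{sss:tau}.
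The equivalence does not change if $\varpi$ is replaced by a non-unit divisor $\varpi_1$.
Indeed, the tube of an $R/\varpi_1$-algebra $B_1$ is the image of $C\mapsto\Hom(B_1,C/\varpi_1)$ under the left adjoint of $\Theta_K$.
\end{rem}

Since $K^\circ/\varpi\simeq K^{\flat\circ}/\varpi^\flat$ for a suitable $\varpi^\flat$ \cite[Lemma~3.4]{Sch12}, we get:

\begin{cor}\label{cor:tilt}
For every perfectoid field $K$ there is a canonical equivalence $\RigH(K)\simeq\RigH(K^\flat)$.
\end{cor}

On spaces with good reduction the equivalence is the expected one.

\begin{cor}\label{cor:good}
The equivalence of Theorem~\ref{thm:main} takes $\fX_\eta$ to $\fX'_\eta$ in each of the following cases, compatibly with morphisms that have the same reduction.
\begin{thmlist}
\item $\fX$ and $\fX'$ are quasi-compact smooth formal schemes over $K^\circ$ and $K'^\circ$, with isomorphic reductions over $\Lambda$.
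\item $K'=K^\flat$, the extension $L/K$ is finite, and $\fX$ and $\fX'$ are smooth affine formal schemes over $L^\circ$ and $L^{\flat\circ}$, with isomorphic reductions over $L^\circ/\varpi\simeq L^{\flat\circ}/\varpi^\flat$.
\end{thmlist}
In particular, $\Spa(L)$ corresponds to $\Spa(L^\flat)$.
\end{cor}

\begin{proof}
By Zariski descent we may assume that $\fX=\Spf(A)$.
Then $A$ is cotangent smooth (Notation~\ref{not:cs} and Theorem~\ref{thm:GRB}), and it is a filtered union of coordinate rings of affine models of $\fX_\eta$ over $R$.
Proposition~\ref{prop:tubular} gives $G(\fX_\eta)\simeq\Theta_K(G)(\ov A)$, naturally in $G$ and $\fX$.
The same holds over $K'$, and we conclude by the Yoneda lemma.
\end{proof}

Any equivalence preserves products, and by Corollary~\ref{cor:good} this one preserves the pointed unit circle.
Hence:

\begin{cor}\label{cor:stable}
In the situation of Theorem~\ref{thm:main} there are symmetric monoidal equivalences
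\[
  \RigSH^\eff(K)\simeq\RigSH^\eff(K'),\qquad \RigSH(K)\simeq\RigSH(K'),
\]
and likewise with coefficients in any commutative ring spectrum, such as $\Z$ or $\mathbf F_p$.
\end{cor}

\begin{exam}
The completions of $\Q_p(p^{1/p^\infty})$, $\Q_p(\mu_{p^\infty})$ and $\mathbf F_p(\!(t)\!)(t^{1/p^\infty})$ have equivalent categories $\RigH$.
So do $\mathbf C_p$ and the completed algebraic closure of $\mathbf F_p(\!(t)\!)$.
\end{exam}

\begin{rem}
That $K$ is perfectoid enters only through the density of its value group and through Theorem~\ref{thm:GRB}.
The latter fails for discretely valued fields, already for $\Z_p\to\ov\Z_p$.
We do not treat bases other than fields, and we do not compare our equivalence with Vezzani's after \'etale and rational localization.
\end{rem}

\subsection{Tubular neighbourhoods}

The proof of Theorem~\ref{thm:main} occupies the rest of this section.
We begin with the local computation behind full faithfulness.

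\begin{notat}\label{not:cs}
We call an $R$-algebra $A$ \emph{cotangent smooth} if it is flat and $\bL_{\ov A/\Lambda}$ is a flat $\ov A$-module in degree zero.
This property passes to smooth $A$-algebras, to $\varpi$-adic completions and to filtered colimits.
\end{notat}

Our main input is the following result; see \cite[Theorem~6.5.8 and Corollary~6.5.21]{GR} in characteristic $p$ and \cite[\S3]{Bou} in general.

\begin{thm}[Gabber--Ramero, Bouis]\label{thm:GRB}
Let $V$ be a valuation ring extension of $R$.
Then $\bL_{(V/p)/(R/p)}$ is a flat $V/p$-module in degree zero.
In particular, $V$ is cotangent smooth.
\end{thm}

\begin{lem}\label{lem:local}
Let $O$ be a flat local $R$-algebra in which $\varpi$ is not invertible and every admissible ideal is principal.
Then $V=O/\bigcap_m\varpi^mO$ is a valuation ring extension of $R$ with $\ov V=\ov O$.
In particular, $O$ is cotangent smooth.
\end{lem}

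\begin{proof}
In a local ring, any generating set of a principal ideal contains a generator.
If $f\notin\varpi^mO$, it follows that $f$ generates $(f,\varpi^m)$, so $f$ divides $\varpi^m$.
Then $(f,g)$ is admissible for every $g$, so one of $f$ and $g$ divides the other.
Finally $V$ is a domain, since it is $\varpi$-torsion-free and its nonzero elements divide powers of $\varpi$.
\end{proof}

\subsubsection{}\label{sss:stalks}
If $\fU\to\fX$ is \'etale, then every admissible blow-up of $\fU$ is dominated by the pullback of an admissible blow-up of $\fX$.
This follows from flattening \cite[Theorem~4.1]{BL2}, because a flat admissible blow-up is an isomorphism.

Let $x$ be a point of the limit of the admissible blow-ups $\fX'$ of some $\fX\in\sF$.
A \emph{neighbourhood} of $x$ is an affine Nisnevich neighbourhood $\fU$ of the image of $x$ in some $\fX'$.
These form a cofiltered system, and the stalk $E_x=\colim E(\fU)$ of a presheaf is unchanged by sheafification.
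Put $A_x=\colim\sO(\fU)$ and $W_x=\ov{A_x}$.
Lemma~\ref{lem:local} applies to $\colim\sO_{\fX',x}$, so $W_x=\ov V$ for a henselian valuation ring extension $V$ of $R$.
In particular $A_x$ is cotangent smooth.

These stalks form a conservative family of points; see \cite[\S1.4]{AGV}.
Briefly, suppose given a neighbourhood of each $x$.
For a model and a finite subfamily defined on it, the locus where the subfamily is not completely decomposed is compact in the constructible topology.
These loci have empty limit, so one of them is empty.

\begin{lem}\label{lem:torsor}
Let $E\to E'$ be a map of sheaves of sets that is a torsor under a sheaf of $\sO^+$-modules over $E'$.
Then it becomes invertible in $\RigH(K)$.
\end{lem}

\begin{proof}
The sheaf $E'$ is a colimit of representables over which the torsor is trivial.
Over each of them, scalar multiplication contracts the module onto its zero section.
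The claim follows since colimits of sheaves are universal.
\end{proof}

\begin{prop}\label{prop:tubular}
Let $(\fU_i)$ be a cofiltered system of affine objects of $\sF$ such that $A=\colim\sO(\fU_i)$ is cotangent smooth.
Then for every $G\in\RigH(K)$ the canonical map
\[
  \Theta_K(G)(\ov A)\to\colim_i G(\fU_i)
\]
is an equivalence.
\end{prop}

\begin{proof}
For $N\ge1$ put $T_N(B)=\Hom_R(B,\sO^+/\varpi^N)$ and
\[
  M_N=\colim_{B\to A}\Maps(T_N(B),G),
\]
where $B$ runs over the finitely presented $R$-algebras mapping to $A$.
Then $M_1=\Theta_K(G)(\ov A)$.
Since $A/\varpi^N$ is the colimit of the finitely presented algebras $\sO(\fU_i)/\varpi^N$, we also have $M_N\simeq\colim_i\Maps(T_N(\sO(\fU_i)),G)$.

\emph{Step 1: the map $M_N\to M_{N+1}$ is an equivalence.}
Let $I_N(B)\subset T_N(B)$ be the image of $T_{N+1}(B)$.
The map $T_{N+1}(B)\to I_N(B)$ is a torsor under $\Der_R(B,\varpi^N\sO^+/\varpi^{N+1}\sO^+)$, so $G$ inverts it by Lemma~\ref{lem:torsor}.
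It remains to factor each $B\to A$ through some $B'$ such that $T_N(B')\to T_N(B)$ lands in $I_N(B)$.

A presentation of $B$ gives a complex $Q=[B^r\to B^m]$ and a map $Q\to\bL_{B/R}$ that is bijective on $H_0$ and surjective on $H_1$.
Thus $\Ext^1_B(\bL_{B/R},M)$ injects into $\Ext^1_B(Q,M)$ for every $B$-module $M$.
By Lazard's theorem, the map from the perfect complex $Q\otimes_B\ov A$ to the flat module $\bL_{\ov A/\Lambda}=\bL_{A/R}\otimes^{\mathrm L}_A\ov A$ factors through a finite free module in degree zero.
This factorization descends to some $B'$.
Consequently the map
\[
  \Ext^1_{B'}(\bL_{B'/R},M)\to\Ext^1_B(\bL_{B/R},M)
\]
vanishes for every $\ov{B'}$-module $M$.
A section of $T_N(B')$ is locally a map $B'\to C/\varpi^N$ with $C$ flat.
The obstruction to lifting it to $C/\varpi^{N+1}$ lies in the first group, for $M=\ov C$.
So its restriction to $B$ lifts.

\emph{Step 2: the map $\colim_NM_N\to\colim_iG(\fU_i)$ is an equivalence.}
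It suffices to treat a single $\fU=\Spf(R\langle t_1,\dots,t_m\rangle/(f_1,\dots,f_r))$, with generic fibre $U$.
Write $|f|=\max_j|f_j|$ and $U(N)=\{|f|\le|\varpi|^N\}\subset\B^m$.
This is a torsor over $T_N(\sO(\fU))$ under $(\varpi^N\sO^+)^m$.
We must therefore show that $\colim_NG(U(N))\to G(U)$ is an equivalence.

Let $\mathfrak a\subset K\langle t\rangle$ be the ideal of $U$.
As $U$ is smooth, its conormal sequence splits.
So there are $h_1,\dots,h_m\in\mathfrak a$ with $f_j+\sum_lh_l\,\partial f_j/\partial t_l\in\mathfrak a^2$ for all $j$.
By Taylor's formula there is a constant $c=|\varpi|^{-N_0}$ such that
\[
  |h(t)|\le c|f(t)|,\qquad |f(t+h(t))|\le c|f(t)|^2
\]
wherever $c|f(t)|<1$.
For $N>N_0$, the iterates of $t\mapsto t+h(t)$ therefore converge to a retraction $\rho:U(N)\to U$ with $|\rho(t)-t|\le c|f(t)|$.
The formula $(t,s)\mapsto t+s(\rho(t)-t)$ defines compatible maps $U(N+N_0)\times\B^1\to U(N)$.
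They exhibit $U$ as a $\B^1$-deformation retract of the pro-object $(U(N))_N$.
\end{proof}

\subsection{Truncated objects}

The main induction will only apply to truncated sheaves.
The next statement shows that this is enough.

\begin{prop}\label{prop:postnikov}
Every object of $\RigH(K)$ is the limit of a tower of truncated objects of $\RigH(K)$.
\end{prop}

The argument adapts Morel's weak connectivity estimate \cite{Mor} and Lurie's bound for the Nisnevich homotopy dimension \cite[\S3.7]{Lur}; see \cite{BK} for schemes over a general base.
For $\fX\in\sF$ and $z\in\fX_k$, write $\hgt z=\dim\sO_{\fX_k,z}$.
Call a map of presheaves on $\sF$ \emph{weakly $n$-connected} if, for all $\fX$ and $z$, it is $(n-\hgt z)$-connected on the Nisnevich stalk of $\fX$ at $z$.
Its diagonal is then weakly $(n-1)$-connected.

\begin{lem}\label{lem:weak}
Let $f:E\to E'$ be a weakly $n$-connected map between presheaves on $\sF$ that satisfy Nisnevich descent.
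\begin{thmlist}
\item Every section $s\in E'(\fY)$ lifts to $E$ over an open subset containing all points of height $\le n$.
\item Let $\fY\to\fX$ be a morphism of equidimensional objects with $\dim\fY_k=\dim\fX_k+e$, and let $z\in\fX_k$.
Then $\colim_\fU f(\fY\times_\fX\fU)$ is $(n-e-\hgt z)$-connected, where $\fU$ runs over the Nisnevich neighbourhoods of $z$.
\end{thmlist}
\end{lem}

\begin{proof}
For (i) we use induction on $n$, the case $n<0$ being trivial.
Let $\fY^\circ$ be a maximal open subset over which $s$ lifts.
Suppose that its complement has a generic point $y$ of height $\le n$.
Then $s$ lifts over a Nisnevich neighbourhood $(\fN,y')$ of $y$.
After shrinking, $\fN\to\fY$ is an open immersion over the reduced complement of $\fY^\circ$.
Apply the induction hypothesis to the diagonal of $f$.
It shows that the two lifts on $\fN\times_\fY\fY^\circ$ are homotopic outside a closed subset $C$ whose points have height $\ge n$.
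The points of the closure of $C$ in $\fN$ that are not in $C$ have height $>n$, so $y'$ is not among them.
After removing this closure from $\fN$, the two lifts glue by Nisnevich excision.
This contradicts the maximality of $\fY^\circ$.

For (ii), by passing to iterated diagonals it suffices to prove surjectivity on $\pi_0$ when $n\ge e+\hgt z$.
By (i), a section over $\fY\times_\fX\fU$ lifts outside a closed subset of dimension less than $\dim\fY_k-n\le\dim\ov{\{z\}}$.
The closure of the image of this subset in $\fU_k$ does not contain $z$, so we may remove it from $\fU$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:postnikov}]
Let $P_nG$ be the reflection of $G\in\RigH(K)$ into the $n$-truncated objects of $\RigH(K)$.
Consider four operations on presheaves on $\sF$: objectwise truncation $\tau_{\le n}$, Nisnevich sheafification $L_{\mathrm{nis}}$, and
\[
  L_{\mathrm{bl}}E(\fX)=\colim_{\fX'\to\fX}E(\fX'),\qquad
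  \Sing E(\fX)=|E(\fX\times\widehat\Delta^\bullet)|,
\]
where $\fX'$ runs over the admissible blow-ups of $\fX$.
Each enforces one of the four conditions defining an $n$-truncated object of $\RigH(K)$, and none changes the maps into such an object.
The four conditions are stable under filtered colimits.
So $P_nG$ is the colimit of the iterates of $L_{\mathrm{nis}}\Sing L_{\mathrm{nis}}L_{\mathrm{bl}}L_{\mathrm{nis}}\tau_{\le n}$ on $G$.

We claim that the map $f$ from $G$ to each intermediate term is weakly $n$-connected.
This property is clearly preserved by $\tau_{\le n}$ and $L_{\mathrm{nis}}$.
The other two operations fix $G$.
The stalk of $L_{\mathrm{bl}}f$ at $z$ is a filtered colimit of maps as in Lemma~\ref{lem:weak}(ii) with $e=0$.
The stalk of $\Sing f$ is the realization of a simplicial map that is $(n-e-\hgt z)$-connected in degree $e$, by the same lemma.
It is therefore $(n-\hgt z)$-connected, by the skeleton filtration.

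Thus $G\to P_nG$ is weakly $n$-connected.
Lemma~\ref{lem:weak}(ii) with $\fX=\Spf(R)$ shows that $G(\fY)\to P_nG(\fY)$ is $(n-\dim\fY_k)$-connected.
Hence $G\simeq\lim_nP_nG$.
\end{proof}

\subsection{Blow-ups modulo \texorpdfstring{$\varpi$}{a pseudo-uniformizer}}

\subsubsection{}\label{sss:tau}
Fix $K'$ as in Theorem~\ref{thm:main}.
Let $\sW$ be the class of $\Lambda$-algebras obtained by reducing a henselian valuation ring extension of $K^\circ$ or of $K'^\circ$.
Every $W\in\sW$ is a henselian local ring, faithfully flat over $\Lambda$, whose ideals are totally ordered.
By Theorem~\ref{thm:GRB}, $\bL_{W/\Lambda}$ is flat in degree zero.
The class $\sW$ is closed under ultraproducts.

A finite family of finitely presented maps $B\to B_i$ is a \emph{$\tau$-cover} if every map from $B$ to a member of $\sW$ factors through some $B_i$.
Nisnevich covers are $\tau$-covers.
An infinite family with this lifting property has a finite subfamily that is a $\tau$-cover, and a $\tau$-cover of a filtered colimit descends to a $\tau$-cover at some stage.
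Indeed, a failure of either statement gives a directed family of $\sW$-points without lifts, and their ultraproduct is a $\sW$-point without a lift.

This has two consequences.
First, a truncated $\tau$-sheaf in $\sP(\Lambda)$ satisfies $\tau$-descent on all $\Lambda$-algebras, since filtered colimits commute with totalizations of $n$-truncated spaces.
Second, a map of truncated finitary $\tau$-sheaves on $B$-algebras is an equivalence if it is so on all $B$-algebras in $\sW$.

\begin{notat}
An \emph{invariant sheaf of level $n$} on a quasi-compact quasi-separated $\Lambda$-scheme $S$ is a finitary $\A^1$-invariant $\tau$-sheaf of $n$-truncated spaces on affine $S$-schemes.
We extend it to quasi-compact quasi-separated $S$-schemes by Zariski descent, and to pro-schemes by taking the colimit.
The paths between two of its sections over $S$ form an invariant sheaf of level $n-1$.

For a flat $R$-algebra $A$ and an $\ov A$-algebra $B$, consider the pro-scheme
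\[
  Z(A)_B=(\Bl_I(A)\otimes_AB)_I,
\]
where $I$ runs over the admissible ideals of $A$.
We put $Z(A)=Z(A)_{\ov A}$.
This is unchanged by completing $A$, and it takes filtered colimits of algebras to limits.
If $\Spec(A_1)$ is open in some $\Bl_I(A)$, its preimage in $Z(A)$ is $Z(A_1)$, since admissible ideals extend from quasi-compact opens and admissible blow-ups compose.
\end{notat}

For an ideal $J\subset A$ containing $\varpi$, the \emph{dilatation} is the subring $A[J/\varpi]\subset A[1/\varpi]$.
Its reduction modulo $\varpi$ is an $A/J$-algebra.

\begin{lem}\label{lem:dilatation}
Let $A$ be cotangent smooth and let $A\to W$ be a surjection onto some $W\in\sW$, with kernel $J$.
Put $D=A[J/\varpi]$.
Then $\ov D$ is a filtered colimit of polynomial $W$-algebras.
In particular, $D$ is cotangent smooth.
\end{lem}

\begin{proof}
The map $\bL_{\ov A/\Lambda}\otimes W\to\bL_{W/\Lambda}$ is a surjection of flat modules.
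So $\bL_{W/\ov A}\simeq N_0[1]$ with $N_0$ flat.
Hence $\bL_{W/A}\simeq N[1]$, where $N=J/J^2$ is an extension of $N_0$ by the free module on the class $\epsilon$ of $\varpi$.
As $N$ is flat, $\gr_JA=\Sym_WN$ by Quillen's theory \cite{Qui}: the derived $J$-adic filtration has the discrete graded pieces $\Sym^m_WN$, and so computes the ordinary ones.
Therefore
\[
  \ov D=D/JD=(\gr_JA)[\epsilon^{-1}]_0=\Sym_W(N)/(\epsilon-1).
\]
Write $N_0$ as a filtered colimit of finite free modules.
The extension splits over each of them, so the right-hand side is a filtered colimit of polynomial algebras.
\end{proof}

\begin{lem}\label{lem:fibre}
Let $A$ be flat, let $J\subset A$ be an ideal containing $\varpi$, and put $D=A[J/\varpi]$.
For every invariant sheaf $F$ on a term of $Z(A)_{A/J}$, the map $F(Z(A)_{A/J})\to F(Z(D))$ is an equivalence.
\end{lem}

\begin{proof}
Let $J_0\subset J$ be finitely generated and contain $\varpi$.
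Let $X$ be an admissible blow-up of $\Spec(A)$ on which $J_0$ and $(J_0,a)$ are invertible, and let $X^\circ\subset X$ be the open subset where $\varpi$ generates $J_0$.
The $X^\circ$ are cofinal among the admissible blow-ups of $A[J_0/\varpi]$.
So $Z(D)$ is the limit, over $J_0$ and $X$, of the schemes $X^\circ\otimes_AA/J$.
It suffices to show that the open immersion $X^\circ\otimes_AA/J\to X\otimes_AA/J$ is surjective on $\sW$-points.

Such a point is a local map $O\to W$ from a local ring of $X$ that kills a generator $g$ of $J_0O$.
Write $\varpi=gt$; we need $t$ to be a unit.
Since $a\ne0$ in $W$, the element $g$ does not divide $a$.
So $g=ah$ for some $h$, and $b=ht$.
In $W$ the annihilators of $a$ and $b$ are $bW$ and $aW$, by flatness over $\Lambda$.
From $ah=0$ we get $h=bw$ for some $w\in W$.
Then $b(1-wt)=0$, so $1-wt\in aW$.
Thus $t$ is a unit in $W$, and hence in $O$.
\end{proof}

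The following is the heart of the proof.

\begin{prop}\label{prop:blowup}
Let $n\ge-2$.
\begin{thmlist}
\item Let $A$ be cotangent smooth, $B$ an $\ov A$-algebra, and $F$ an invariant sheaf of level $n$ on $\Spec(B)$.
Then $F(B)\to F(Z(A)_B)$ is an equivalence.
\item Let $A$ be flat, $A'=A[t]$ a polynomial algebra on any set of variables, $B$ an $\ov{A'}$-algebra, and $F$ an invariant sheaf of level $n$ on a term of $Z(A)_B$.
Then $F(Z(A)_B)\to F(Z(A')_B)$ is an equivalence.
\end{thmlist}
\end{prop}

\begin{proof}
We first show that (i) implies (ii) at the same level.
By restricting over quasi-compact opens, both sides of (ii) become $n$-truncated sheaves on the spectral space underlying $Z(A)$.
So it suffices to compare their stalks at a point $x$.
Let $O$ be the colimit of the local rings of the $\Bl_I(A)$ at $x$, and put $B_x=O\otimes_AB$.
The map on stalks is
\[
  F(B_x)\to F(Z(O[t])_{B_x}).
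\]
By Lemma~\ref{lem:local}, $O$ and hence $O[t]$ are cotangent smooth, so (i) applies.

We now prove (i) by induction on $n$, the case $n=-2$ being trivial.
Assume (i) and (ii) at level $n-1$.
Applying (i) to sheaves of paths shows that $F(B)\to F(Z(A)_B)$ is always a monomorphism.
For surjectivity we prove the following by a second induction on $N\ge0$, for all $A$, $B$ and $F$ at once.
\begin{quote}
$(*_N)$ If $I\subset A$ is an admissible ideal containing $a^N$, then the image in $F(Z(A)_B)$ of any $\alpha\in F(\Bl_I(A)\otimes_AB)$ comes from $F(B)$.
\end{quote}
For $N=0$ there is nothing to prove, so let $N\ge1$.
As $B$ varies, the fibres of $F(B)\to F(Z(A)_B)$ over $\alpha$ form a $(-1)$-truncated finitary $\tau$-sheaf.
By \ref{sss:tau} we may therefore assume that $B=W$ lies in $\sW$.
Choose a polynomial $A$-algebra $A'$ with a surjection $A'\to W$ of $A$-algebras.
Let $J$ be its kernel and put $D=A'[J/\varpi]$.
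By Lemma~\ref{lem:dilatation}, $D$ is cotangent smooth and $F(W)\simeq F(\ov D)$.

We claim that $\Bl_{ID}(D)=\Bl_{I'}(D)$ for an admissible ideal $I'$ containing $a^{N-1}$.
Since the ideals of $W$ are totally ordered, some $g\in I$ generates $IW$.
Since $\ov D$ is a $W$-algebra, $ID\subset(g,\varpi)$.
There are two cases.

If $g\in aW$, then $ID\subset aD$.
So $ID=aI'$ with $I'$ finitely generated, and $a^{N-1}\in I'$.

Otherwise $a\in gW$, so $a(1-bd)\in gD$ for some $d\in D$.
Where $1-bd$ is invertible, $g$ divides $\varpi$ and so is a non-zero-divisor generating $ID$.
Where $a$ is invertible, $ID$ is the unit ideal.
These two opens cover $\Spec(D)$, because a power of $b$ is divisible by $a$.
So $ID$ is invertible and we may take $I'=D$.

Apply $(*_{N-1})$ to $D$, with $B=\ov D$.
It shows that the image of $\alpha$ in $F(Z(D))$ comes from some $\beta\in F(\ov D)\simeq F(W)$.
Let $E$ be the sheaf of paths from $\alpha$ to $\beta$ on $\Bl_I(A)\otimes_AW$.
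It is invariant of level $n-1$, and $E(Z(D))$ is nonempty.
By (ii) at level $n-1$ and by Lemma~\ref{lem:fibre},
\[
  E(Z(A)_W)\simeq E(Z(A')_W)\simeq E(Z(D)).
\]
So $\alpha$ and $\beta$ agree on $Z(A)_W$, which proves $(*_N)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For $F\in\sP(\Lambda)$, let $u^*F$ be the sheaf associated with $\fX\mapsto F(\Gamma(\fX,\sO)/\varpi)$.
Its stalk at $x$ is $F(W_x)$.
The functor $u^*$ preserves colimits and takes $\Hom(B,-)$ to $T(B)$.
So $u^*$ followed by $\B^1$-localization is left adjoint to $\Theta_K$.

\begin{prop}\label{prop:ff}
The functor $\Theta_K$ is fully faithful.
\end{prop}

\begin{proof}
Let $G\in\RigH(K)$.
The map $u^*\Theta_K(G)\to G$ is an equivalence on all stalks, by Proposition~\ref{prop:tubular} applied to the neighbourhoods of a point.
It therefore induces an equivalence on maps into any truncated sheaf.
By Proposition~\ref{prop:postnikov}, the same holds for maps into any object of $\RigH(K)$.
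So the co-unit of the adjunction is invertible.
\end{proof}

\begin{prop}\label{prop:image}
A truncated object $F\in\sP(\Lambda)$ lies in the essential image of $\Theta_K$ if and only if it is an $\A^1$-invariant $\tau$-sheaf.
\end{prop}

\begin{proof}
The functor $B\mapsto T(B)$ takes tensor products to fibre products.
It takes $\tau$-covers to jointly surjective families, since every $W_x$ lies in $\sW$.
Moreover $T(B[t])=T(B)\times\sO^+/\varpi$.
With Lemma~\ref{lem:torsor}, this shows that every $\Theta_K(G)$ is an $\A^1$-invariant $\tau$-sheaf.

Conversely, let $F$ be a truncated $\A^1$-invariant $\tau$-sheaf.
Define a presheaf on $\sF$ by
\[
  G(\fX)=\colim_{\fX'\to\fX}F(\fX'\otimes_R\Lambda),
\]
where $\fX'$ runs over the admissible blow-ups.
Thus $G(\Spf A)=F(Z(A))$.
It inverts admissible blow-ups.
It satisfies Nisnevich excision because $F$ does, in view of the first paragraph of \ref{sss:stalks}.
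The natural map $u^*F\to G$ is an equivalence on stalks, and both sheaves are truncated, so $G\simeq u^*F$.

Proposition~\ref{prop:blowup}(ii) with $A'=A[t]$ and $B=\ov A[t]$ gives
\[
  G(\Spf A)=F(Z(A))\simeq F(Z(A)\times\A^1)\simeq F(Z(A[t]))=G(\Spf A\times\widehat\A^1).
\]
Hence $G\in\RigH(K)$.

It remains to see that the unit $F\to\Theta_K(G)$ is invertible.
Write a finitely presented $\Lambda$-algebra as $B=A/J$ with $A=R[t_1,\dots,t_m]$.
The completion of $D=A[J/\varpi]$ is a formal model of the tube of $B$.
So on $B$ the unit is the composite
\[
  F(B)\to F(Z(A)_B)\to F(Z(D)).
\]
The first map is an equivalence by Proposition~\ref{prop:blowup}(i), and the second by Lemma~\ref{lem:fibre}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:ff}, $\Theta_K$ is a fully faithful right adjoint.
So it preserves limits and truncated objects, and its essential image is closed under limits.
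By Propositions~\ref{prop:postnikov} and~\ref{prop:image}, this image is the closure under limits of the truncated $\A^1$-invariant $\tau$-sheaves.
The definition of $\tau$ is symmetric in $K$ and $K'$, so $\Theta_{K'}$ has the same image.
The resulting equivalence commutes with the functors $\Theta$, hence with their left adjoints, and therefore preserves tubes.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Finite presentation by tubes}

A smooth affinoid can be defined by inequalities of arbitrarily small radius.
Up to homotopy a single radius suffices, and it may be chosen as close to $1$ as one likes.

\begin{cor}
Every quasi-compact quasi-separated smooth rigid space over $K$ lies in the subcategory of $\RigH(K)$ generated, under finite colimits and retracts, by the affinoids
\[
  \{|f_1|\le|\varpi|,\dots,|f_r|\le|\varpi|\}\subset\B^m,\qquad f_j\in K^\circ[t_1,\dots,t_m].
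\]
Its tilt is built in the same way from smooth affinoids over $K^\flat$.
\end{cor}

\begin{proof}
The subcategory $\RigH(K)$ of presheaves on $\sF$ is closed under filtered colimits, so the generic fibres of objects of $\sF$ are compact.
Since $\Theta_K$ is conservative, the tubes form a set of compact generators.
This gives the first claim, and the second holds because tilting preserves tubes.
\end{proof}

\subsection{Frobenius in characteristic zero}

Base change along the Frobenius automorphism of $K^\flat$ is an auto-equivalence of $\RigH(K^\flat)$.
The relative Frobenius morphisms of smooth rigid spaces define a natural transformation to it from the identity.
Transporting this structure by Corollary~\ref{cor:tilt}, and using Corollary~\ref{cor:good}, we get:

\begin{cor}
Let $K$ be a perfectoid field of characteristic zero.
Then $\RigH(K)$ carries a canonical auto-equivalence $\varphi$ and a natural transformation $\id\to\varphi$.
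The functor $\varphi$ fixes the unit circle, on which the transformation is the map $t\mapsto t^p$.
\end{cor}

\subsection{Removal of characteristic hypotheses}

With \'etale descent and rational coefficients, the structure theory of rigid analytic motives rests on alterations \cite{Ayo,AGV}, which give no information at $p$.
We do not prove either of the two integral statements below.
Our theorem shows that each is a question about characteristic $p$ alone.

\begin{cor}
Each of the following holds for a perfectoid field $K$ if and only if it holds for $K^\flat$.
\begin{thmlist}
\item Every compact object of $\RigSH(K)$ is strongly dualizable.
\item The $\infty$-category $\RigSH(K)$ is generated, under colimits, shifts and Tate twists, by the generic fibres of smooth affine formal $L^\circ$-schemes, where $L$ runs over the finite extensions of $K$.
\end{thmlist}
\end{cor}

\begin{proof}
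For (i) this is immediate from Corollary~\ref{cor:stable}.
For (ii), the finite extensions of $K$ and $K^\flat$ correspond under tilting, and every smooth affine scheme over $L^\circ/\varpi$ lifts to a smooth formal scheme over both $L^\circ$ and $L^{\flat\circ}$.
So the two sets of generators correspond, by Corollary~\ref{cor:good}(ii).
\end{proof}

\begin{rem}
For $K=\mathbf C_p$, statement (ii) is an integral motivic form of the semistable reduction conjecture.
It is thus equivalent to its counterpart over the completed algebraic closure of $\mathbf F_p(\!(t)\!)$.
\end{rem}

\end{document}
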